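\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sF}{\mathsf F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tri}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Typical Lyapunov-optimizing measures]{Zero entropy and periodicity of Lyapunov-optimizing measures of typical matrix cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the invariant measures that optimize the top Lyapunov exponent of a one-step cocycle of $d\times d$ matrices. For almost every choice of the matrices, and also for a generic choice, all maximizing measures have zero entropy. So do all minimizing measures if the cocycle is dominated. Bochi and Rams reached this conclusion for dominated $2\times2$ cocycles under a nonoverlapping condition. For $2\times2$ matrices with positive determinants, or with positive entries, we prove more: on an open set of full measure, the optimizing measures are carried by finitely many periodic orbits. This establishes Maesumi's generic finiteness conjecture for these matrices.
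\end{abstract}
\maketitle

\section{Introduction}

Orbits that optimize a typical observable over a chaotic system are expected to be simple. For Birkhoff averages of generic Lipschitz functions over expanding maps, Morris \cite{Mo08} proved that maximizing measures have zero entropy, and Contreras \cite{Co} that they are periodic. For analytic expanding circle maps and analytic potentials, the corresponding results are due to Gao and Shen \cite{GS} and to Gao, Shen and Zhang \cite{GSZ}.

The simplest noncommutative version of the problem asks which products of finitely many given matrices grow fastest, or slowest. There are now only finitely many parameters, so one cannot perturb near a chosen orbit without perturbing everywhere. Bochi and Rams \cite{BR} avoided perturbations altogether, and obtained zero entropy for $2\times2$ matrices under two geometric hypotheses.

We show that zero entropy is typical in every dimension, and that periodicity is typical for large classes of $2\times 2$ matrices.

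\subsection{One-step cocycles and Mather sets}

Fix $k,d\ge2$ and let $T$ be the shift on $k^\Z=\{1,\dots,k\}^\Z$. We write a point $\omega$ as a pair $(x,y)$, with \emph{past} $x=(\dots,\omega_{-1})$ and \emph{future} $y=(\omega_0,\dots)$. The last $n$ letters of $x$ form the word $x|n$, and the first $n$ letters of $y$ form the word $y|n$.

Given $\sA=(A_1,\dots,A_k)\in\GL(d,\R)^k$ and a word $w=i_1\dots i_n$, put $A_w=A_{i_n}\cdots A_{i_1}$. An invariant probability measure $\mu$ has Lyapunov exponents $\lambda_1(\sA,\mu)\ge\dots\ge\lambda_d(\sA,\mu)$. Let
\[
\lambda^\top(\sA)=\sup_\mu\lambda_1(\sA,\mu),\qquad \lambda^\bot(\sA)=\inf_\mu\lambda_1(\sA,\mu).
\]
The number $e^{\lambda^\top}$ is the joint spectral radius.

We say that $\sA$ is \emph{dominated} over a subshift if the two largest singular values satisfy $\sigma_1(A_w)/\sigma_2(A_w)\ge ce^{\gamma|w|}$ for all words $w$ of the subshift, where $c,\gamma>0$. Let $\cP^\top=\GL(d,\R)^k$, and let $\cP^\bot$ be the open set of tuples that are dominated over the full shift.

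For $\star\in\{\top,\bot\}$ and $\sA\in\cP^\star$, the \emph{Mather set} $K^\star(\sA)$ is the closure of the union of the supports of the measures with $\lambda_1=\lambda^\star$. It is nonempty, and every invariant measure on it has $\lambda_1=\lambda^\star$; see \cite{Mo13} for $\top$ and \S\ref{ss:norm} for $\bot$.

\subsection{Zero entropy}

The main theorem of \cite{BR} states that both Mather sets have zero entropy if $d=2$, the tuple is dominated, and a nonoverlapping condition holds. For maximizing measures of pinching and twisting $\mathrm{SL}(2,\R)$-cocycles, Mohammadpour \cite{Moh} replaced these hypotheses by injectivity of the invariant directions on the Mather set.

Bochi and Rams asked whether a typical condition can replace nonoverlapping, whether domination is needed for maximizing measures, and what happens in higher dimension \cite[Appendix~A]{BR}. Our first result addresses the three questions at once.

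\begin{maintheorem}\label{t:zero}
Let $k,d\ge2$ and $\star\in\{\top,\bot\}$. The tuples $\sA\in\cP^\star$ for which $K^\star(\sA)$ has zero topological entropy form a dense $G_\delta$ subset of $\cP^\star$ of full Lebesgue measure.
\end{maintheorem}

For maximizing measures there is thus no hypothesis at all. For minimizing measures some hypothesis is necessary, by the positive entropy theorem of \cite{BR}.

\subsection{Periodicity}

Bousch and Mairesse \cite{BM} found tuples with no periodic maximizing measure. Maesumi \cite[Conjecture~8]{Ma} conjectured that such tuples form a null set, and they are also expected to be nowhere dense \cite{BL}. The maximizing measures have been described for particular families of pairs of $2\times2$ matrices; see \cite{MS,JP,La,Ga}.

Let $\mathcal G\subset\GL(2,\R)^k$ be the set of tuples in which all determinants are positive or all entries are positive.

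\begin{maintheorem}\label{t:periodic}
Let $d=2$, $k\ge2$ and $\star\in\{\top,\bot\}$. There is an open and dense subset of $\mathcal G\cap\cP^\star$, of full Lebesgue measure, on which $K^\star(\sA)$ is a finite union of periodic orbits.
\end{maintheorem}

In particular, for these tuples the joint spectral radius is attained by a finite product. The Mather set can consist of two orbits on a nonempty open subset of $\mathcal G$ \cite{BL}, so ``finite union'' cannot be improved. We do not prove Maesumi's conjecture in the remaining cases; see Appendix~\ref{s:appendix}.

\subsection{Organization of the paper and overview of the proofs}

Section~\ref{s:prelim} contains preliminaries. In Section~\ref{s:optimal} we show that, on optimal orbits, the fastest directions compatible with a given future lie in a proper subspace. This extends to all dimensions the step of \cite{BR} in which one invariant direction determines the other. In Section~\ref{s:persist} we show that, for almost every tuple, such a coincidence persists under complex perturbations. In Section~\ref{s:zero} we show that a persistent coincidence is incompatible with positive entropy. That argument plays concentration against exponential separation, in the spirit of Hochman \cite{Ho}.

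Theorem~\ref{t:periodic} is proved in Section~\ref{s:periodic}. The cross-ratio inequality of \cite{BM,BR} makes an infinite minimal subset of the Mather set resemble an interval exchange. We attach Jacobi matrices to it, and show that their spectral gaps are dense but carry only finitely many labels, which is absurd.

\section{Preliminaries}\label{s:prelim}

The letters $C,c$ denote positive constants that may change from line to line. Tuples are regarded as points of $\R^M$ or $\C^M$, where $M=kd^2$, with the maximum norm $|\cdot|$.

\subsection{Invariant directions}\label{ss:directions}

Let $\sF$ be a tuple of automorphisms of a real or complex Euclidean space $V$ of dimension $D$. Let $\mu$ be ergodic with $\lambda_1>\lambda_2$. The fastest Oseledets direction is a line $e(x)$ that depends only on the past. The slower directions span the kernel of a linear form $\xi(y)$ that depends only on the future. If $\chi<\lambda_1-\lambda_2$, then for almost every $x$ and all large $n$,
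\begin{equation}\label{e:rankone}
F_{x|n}/\|F_{x|n}\|\ \text{ is within $e^{-\chi n}$ of an operator with image } e(x).
\end{equation}

Let $\mu_y$ be the conditional law of the past given the future. Let $U(y)$ be the smallest subspace that contains $e(x)$ for $\mu_y$-almost every $x$. Then $F_{y_0}U(y)\subset U(Ty)$ almost surely. By ergodicity, $\dim U$ is almost surely constant and this inclusion is an equality.

We call $\mu$ \emph{degenerate} for $\sF$ if $\lambda_1>\lambda_2$ and $U\ne V$. A \emph{sample} is obtained by choosing $y$ at random and then choosing independent pasts $x^1,x^2,\dots$ with law $\mu_y$. Degeneracy means that $e(x^1),\dots,e(x^D)$ almost surely fail to span $V$.

We use the following standard properties of a tuple that is dominated over a subshift \cite{BGo,Ru}. The directions $e$ and $\ker\xi$ are everywhere defined, transverse and H\"older continuous, and \eqref{e:rankone} holds uniformly for some $\chi>0$. For all words $ww'$ of the subshift,
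\begin{equation}\label{e:mult}
\|F_{ww'}\|\ge c\,\|F_w\|\,\|F_{w'}\|.
\end{equation}
Domination persists, with uniform constants, over some subshift of finite type containing the given one and for all nearby complex tuples. The directions depend holomorphically on the tuple.

\subsection{Irreducibility}

Extend $w\mapsto B_w$ to the free group on $k$ letters. For $1\le p<d$, let $V=\wedge^p\C^d$ and $D=\dim V$.

\begin{lemma}\label{l:irred}
Let $g,h$ be noncommuting elements of the free group, of length at most $2n$. There is a nonzero integer polynomial $P$ of degree at most $Cn$ with the following property. If $\sB$ lies in a given compact subset of $\GL(d,\C)^k$, and both $\wedge^pB_g$ and $\wedge^pB_h$ move some subspace $0\ne U\ne V$ by at most $\eta$, then $|P(\sB)|\le e^{Cn}\eta$. The constants do not depend on $g,h,n$.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.1]{BGGT}, $\mathrm{SL}(d,\C)$ contains a free group of rank two, hence one of rank $k$, in which any two noncommuting elements generate a Zariski dense subgroup. For its generating tuple, $\wedge^pB_g$ and $\wedge^pB_h$ act irreducibly on $V$. By Burnside's theorem, some $D^2$ products of these two matrices, each with at most $D^2$ factors, form a basis of $\operatorname{End}V$.

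Let $P(\sB)$ be the determinant of these $D^2$ products, with each $B_i^{-1}$ replaced by the adjugate of $B_i$. The determinant vanishes when the two matrices preserve $U$. Under the hypothesis they are within $e^{Cn}\eta$ of a pair that does, and their norms are at most $e^{Cn}$.
\end{proof}

In particular, if the entries of $\sA$ are algebraically independent, then any two noncommuting words act irreducibly on each $\wedge^p\C^d$ with $1\le p<d$.

\subsection{Polynomials near typical points}

For a real polynomial $P$ and $\sA\in\R^M$, let $\Lambda(P,\sA)$ be the least $\Lambda\in[1,\infty]$ such that $|\partial^\alpha P(\sA)|\le\Lambda^{|\alpha|}|P(\sA)|$ for all $\alpha$. By Taylor's formula,
\begin{equation}\label{e:double}
|P(\sA+t)|\le e^M|P(\sA)|\qquad\text{for } t\in\C^M,\ |t|\le1/\Lambda(P,\sA).
\end{equation}

\begin{lemma}\label{l:double}
For each $n$, let $\kappa_n$ be a finitely supported measure of mass at most $C$ on the polynomials of degree at most $Cn$. Then for almost every $\sA$ and all large $n$,
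\[
\int\Lambda(P,\sA)^{1/2}\,d\kappa_n(P)\le n^{M+4}.
\]
\end{lemma}

\begin{proof}
If $\Lambda(P,\sA)>s\ge1$, then $|\partial_j\partial^\alpha P|>s|\partial^\alpha P|$ at $\sA$ for one of $O(n^M)$ pairs $(j,\alpha)$. On a line parallel to the $j$th axis, this inequality holds only within distance $Cn/s$ of the at most $Cn$ complex roots of $\partial^\alpha P$. So in a fixed cube the set $\{\Lambda>s\}$ has measure $O(n^{M+2}/s)$, and the integral of $\Lambda^{1/2}$ over the cube is $O(n^{M+2})$. Hence the series $\sum_n n^{-M-4}\int\Lambda^{1/2}d\kappa_n$ converges almost everywhere.
\end{proof}

\section{Properties of Lyapunov-optimal orbits}\label{s:optimal}

\subsection{Normalizations}\label{ss:norm}

An irreducible tuple has an \emph{extremal norm}, that is, a norm with $\tri{A_i}\le e^{\lambda^\top}$ for all $i$ \cite{Wi}. If $\mu$ is maximizing, the $\mu$-average of $\log\tri{A_w}$ over words of length $n$ is at least $n\lambda^\top$, by subadditivity. Therefore
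\begin{equation}\label{e:extremal}
\tri{A_w}=e^{|w|\lambda^\top}\quad\text{for every word $w$ of }K^\top.
\end{equation}

Now let $\sA$ be dominated over a subshift $Y$. Choose nonzero vectors $v(x)\in e(x)$, defined up to sign and H\"older continuous in $x$. Define $\psi$ on $Y$ by
\[
A_{y_0}v(x)=\pm e^{\psi(x,y)}v(xy_0).
\]
We say that $v$ \emph{calibrates} a subshift $Z\subset Y$ if $\psi=\lambda^\star$ on $Z$, while on $Y$ we have $\psi\le\lambda^\top$ (if $\star=\top$) or $\psi\ge\lambda^\bot$ (if $\star=\bot$). In that case, for $(x,y)\in Z$ and $(x',y)\in Y$,
\begin{equation}\label{e:cross}
\frac{|\xi(y)v(x')|}{|\xi(y)v(x)|}=\lim_{n\to\infty}\frac{\|A_{y|n}v(x')\|}{\|A_{y|n}v(x)\|}\quad
\begin{cases}\le1&\text{if }\star=\top,\\ \ge1&\text{if }\star=\bot.\end{cases}
\end{equation}

For $\sA\in\cP^\bot$ there is a $v$ that calibrates $K^\bot$, with $Y=k^\Z$. Indeed, $\varphi=\log\|A_{y_0}|e(x)\|$ is a H\"older function of the one-sided sequence $xy_0$. Ma\~n\'e's lemma \cite{CLT} gives a function $u$ such that $\varphi(xy_0)+u(x)-u(xy_0)\ge\lambda^\bot$, with H\"older norm bounded in terms of that of $\varphi$. Take $v(x)$ of length $e^{u(x)}$. The minimizing measures are exactly those on whose support $\psi=\lambda^\bot$.

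\subsection{Optimizing measures are degenerate}

\begin{proposition}\label{p:degenerate}
Let $\sA\in\cP^\star$ have algebraically independent entries. Let $\mu$ be an ergodic nonperiodic measure with $\lambda_1(\sA,\mu)=\lambda^\star$. Then there is $p<d$ such that $\mu$ is degenerate for $\sF=\wedge^p\sA$, and \eqref{e:mult} holds on the support of $\mu$.
\end{proposition}

\begin{proof}
We first choose $p$, and normalize $v(x)\in e(x)$ and $\xi(y)$ so that
\begin{equation}\label{e:touch}
|\xi(y)v(x)|=1\ \ \mu\text{-a.e.},\qquad
|\xi(y)v(x')|\ \begin{cases}\le1&\text{if }\star=\top,\\ \ge1&\text{if }\star=\bot,\end{cases}
\end{equation}
the inequality holding whenever $\xi(y)$ and $v(x')$ are defined.

If $\star=\bot$, take $p=1$, take a calibrating $v$, and scale $\xi(y)$ so that $\min_{x'}|\xi(y)v(x')|=1$. Then \eqref{e:cross} gives \eqref{e:touch}.

If $\star=\top$, let $p$ be the multiplicity of the top exponent of $\mu$. The numbers $\frac1d\log|\det A_i|$ are distinct and at most $\lambda^\top$. If $p=d$, their $\mu$-average equals $\lambda^\top$, and $\mu$ sits on a fixed point. So $p<d$. For $\sF=\wedge^p\sA$, the measure $\mu$ is maximizing and has a simple top exponent.

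Rescale $\sF$ so that this exponent is $0$. By Lemma~\ref{l:irred} there is an extremal norm, and \eqref{e:extremal} gives \eqref{e:mult}. Let $v(x)$ and $\xi(y)$ have norm one for this norm and its dual. The function $\log\tri{F_{y_0}v(x)}\le0$ has integral zero, so $\tri{F_{y|n}v(x)}=1$ almost surely. Hence, for every vector $u$,
\[
|\xi(y)u|/|\xi(y)v(x)|=\lim_n\tri{F_{y|n}u}\le\tri{u}.
\]
This gives \eqref{e:touch}.

Suppose now that $\mu$ is not degenerate. Then for almost every $y$ there is a basis $v_1,\dots,v_D$ consisting of vectors $\pm v(x)$ and satisfying $\xi(y)v_j=1$ for all $j$. Such a basis determines the form $\xi(y)$, and we claim that this dependence is locally constant.

Let $(v_j)$ and $(v_j')$ be two nearby bases of this kind, with forms $\xi$ and $\xi'$, and put $\eta=\xi'-\xi$. The numbers $\xi'v_j$ and $\xi v_j'$ are positive. So by \eqref{e:touch}, $\eta v_j$ and $\eta v_j'$ have weakly opposite signs. Hence $|\eta v_j|\le\|\eta\|\,\|v_j-v_j'\|$ for all $j$. If $(v'_j)$ is close enough to $(v_j)$, this forces $\eta=0$.

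Consequently $\ker\xi(y)$ takes countably many values, and is constant on a set of positive measure. All return words to this set preserve one hyperplane. By Lemma~\ref{l:irred} they commute, so they are powers of a single word. By Poincar\'e recurrence $\mu$ is periodic, a contradiction.
\end{proof}

\section{Persistence of coincidences}\label{s:persist}

Fix $p<d$, and write $F_w(\sB)=\wedge^pB_w$. To a $D$-tuple $\mathbf w$ of words of length $n$ we attach the multilinear form
\[
R_{\mathbf w}(\sB)(u_1,\dots,u_D)=\det\big(F_{w^1}(\sB)u_1,\dots,F_{w^D}(\sB)u_D\big).
\]
Its coefficients are polynomials in $\sB$ of degree $O(n)$. Let $\Lambda(\mathbf w,\sA)$ be the maximum of $\Lambda(P,\sA)$ over these coefficients $P$. For pasts $\mathbf x=(x^1,\dots,x^D)$, put $\mathbf x|n=(x^1|n,\dots,x^D|n)$.

\subsection{Subexponentially small balls}

\begin{lemma}\label{l:info}
For almost every $\sA$, we have $\frac1n\log\Lambda(\mathbf x|n,\sA)\to0$ in each of the following situations:
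\begin{enumerate}
\item[(a)] in $L^1$, when $\mathbf x$ is a sample of any ergodic measure;
\item[(b)] when $x^1,\dots,x^D$ are any pasts in any subshift of zero entropy.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be a positive rational probability vector on the words of some length $m$. Define a probability $\kappa_n$ on $D$-tuples of words of length $n$ as follows. Cut each word into blocks of length $m$, make all blocks independent with law $\pi$, and make the leftover letters uniform.

There are countably many $\pi$. By Lemma~\ref{l:double}, for almost every $\sA$ and every $\pi$ we have $\sum_{\mathbf w}\kappa_n(\mathbf w)\Lambda(\mathbf w,\sA)^{1/2}\le n^{M+4}$ for large $n$. If $\mathbb P_n$ is the law of $\mathbf x|n$, Jensen's inequality gives
\[
\tfrac12\,\mathbb E\log\Lambda(\mathbf x|n,\sA)\le-H(\mathbb P_n)-\mathbb E\log\kappa_n(\mathbf x|n)+(M+4)\log n .
\]

In case (a), let $h$ be the entropy of the measure. Conditioning on the future shows that $H(\mathbb P_n)\ge Dnh$. If $m$ is large and $\pi$ is close to the $m$-marginal, then $-\mathbb E\log\kappa_n\le Dn(h+\varepsilon)+O(1)$.

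In case (b), $\mathbb P_n$ is a point mass. For large $m$ we can give weight at least $e^{-\varepsilon m}$ to every word of length $m$ of the subshift. In both cases $\varepsilon>0$ is arbitrary.
\end{proof}

\subsection{Balls of fixed size}

Fix $\sA$ and pasts $x^1,\dots,x^D$. For $t\in\C^M$ put
\[
G^j_n(t)=\frac{F_{x^j|n}(\sA+t)}{\|F_{x^j|n}(\sA)\|},\qquad
R_n(t)=\frac{R_{\mathbf x|n}(\sA+t)}{\prod_j\|F_{x^j|n}(\sA)\|}.
\]

\begin{lemma}\label{l:propagate}
Suppose that, for all $n,j$, all $|t|\le r_0$ and all unit vectors $u,u'$:
\begin{enumerate}
\item[(i)] $\|G_n^j(t)\|\le e^{C_0n|t|}$;
\item[(ii)] $\|G^j_n(t)u\wedge G^j_{2n}(t)u'\|\le C_1e^{-\chi n}$;
\item[(iii)] $\|R_n(0)\|\le C_1e^{-\chi n}$;
\item[(iv)] $\liminf_{J\to\infty}2^{-J}\log\Lambda(\mathbf x|2^Jn,\sA)=0$.
\end{enumerate}
Then there is $r_1>0$, depending only on $r_0,C_0,\chi,D$, such that $\|R_n(t)\|\le e^{-\chi n/4}$ for all $|t|\le r_1$ and all large $n$.
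\end{lemma}

\begin{proof}
In this proof $C$ depends only on $C_0,\chi,D$, while $C'$ may also depend on $C_1$. Put
\[
m_n(s)=-\log\sup\{\|R_n(t)\|:|t|\le e^{-s}\}.
\]
By Hadamard's three circles theorem $m_n$ is concave, and by (i), $m_n(s)\ge-Cne^{-s}$.

We first compare $R_n$ with $R_{2n}$. Let $q(t)=\prod_j\|G^j_{2n}(t)\|$, and let $z_j$ be a longest image of a unit vector under $G^j_{2n}(t)$. By (ii), for a unit vector $u_j$ we have
\[
\|z_j\|\,G^j_n(t)u_j=a_jz_j+\epsilon_j,\qquad |a_j|\le\|G_n^j(t)\|,\quad\|\epsilon_j\|\le C_1e^{-\chi n}.
\]
Taking determinants,
\[
q(t)\|R_n(t)\|\le C'e^{Cn|t|}\big(\|R_{2n}(t)\|+e^{-\chi n}\big).
\]

Next we divide by $q$. The function $\log q$ is plurisubharmonic, vanishes at $0$, and is at most $a=2DC_0nr$ for $|t|\le r$. Work in a complex line through $0$, and let $|t|\le r/2$. The Poisson kernel at $t$ of the circle of radius $r$ is at most $3$. So the Poisson integral of $a-\log q\ge0$ is at most $3(a-\log q(0))=3a$. Since $\log\|R_n\|$ is subharmonic, $\|R_n(t)\|\le e^{2a}\sup_{|t'|\le r}q(t')\|R_n(t')\|$. Therefore
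\begin{equation}\label{e:transfer}
m_n(s)\ge\min\{m_{2n}(s-1),\chi n\}-Cne^{-s}-C'.
\end{equation}

Let $s$ be large, and suppose that $m_{2n}(2s)\ge2bn$ with $0\le b\le\chi/2$. Concavity on $[\sqrt s,2s]$ gives
\[
m_{2n}(s-1)\ge(\tfrac12-s^{-1/2})\,2bn-Cne^{-\sqrt s}.
\]
Together with \eqref{e:transfer}, this proves the implication
\begin{equation}\label{e:step}
\frac{m_{2n}(2s)}{2n}\ge b\quad\Longrightarrow\quad\frac{m_n(s)}n\ge b-\frac C{\sqrt s}-\frac{C'}n .
\end{equation}

Fix a large $s_1$ with $4C/\sqrt{s_1}\le\chi/8$, and let $n$ satisfy $2C'/n\le\chi/8$. By (iii), (iv) and \eqref{e:double}, there is $J$ such that $m_{2^Jn}(2^Js_1)\ge2^Jn\chi/2$. Apply \eqref{e:step} $J$ times. The losses add up to at most $\chi/4$, so $m_n(s_1)\ge\chi n/4$. Take $r_1=e^{-s_1}$.
\end{proof}

\begin{proposition}\label{p:persist}
Almost every $\sA\in\GL(d,\R)^k$ has the following properties.
\begin{enumerate}
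\item[(a)] Let $\mu$ be degenerate for $\sF=\wedge^p\sA$, and let \eqref{e:mult} hold on its support. Then $\mu$ is degenerate for $\wedge^p\sB$ for all $\sB$ in a subset of $\C^M$ of positive measure.
\item[(b)] Let $d=2$, and let $\sA$ be dominated over a subshift of zero entropy. If two pasts in this subshift satisfy $e(\sA,x)=e(\sA,x')$, then $e(\sB,x)=e(\sB,x')$ for all $\sB$ near $\sA$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sA$ satisfy Lemma~\ref{l:info} for every $p$. For (a), we check that a sample almost surely satisfies (i)--(iv), with nonrandom $r_0,C_0,\chi$.

Expand $F_w(\sA+t)$ according to the set of positions at which the perturbation $F_i(\sA+t)-F_i(\sA)$ is chosen. By \eqref{e:mult}, a term with $l$ such positions has norm at most $(C_0|t|)^l\|F_w(\sA)\|$. Summing gives (i).

Let $\lambda_i(t)$ be the exponents of $\mu$ for $\wedge^p(\sA+t)$, and put $\chi=(\lambda_1(0)-\lambda_2(0))/4$. Apply Kingman's theorem to $\log\sup_{|t|\le r_0}\|\wedge^2F_{x|n}(\sA+t)\|$. The limit is an infimum of averages at fixed times, so it is close to $\lambda_1(0)+\lambda_2(0)$ when $r_0$ is small. Hence we can choose $r_0\le\chi/C_0$ so that, almost surely for large $n$,
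\begin{equation}\label{e:wedge}
\sup_{|t|\le r_0}\|\wedge^2F_{x|n}(\sA+t)\|\le e^{-2\chi n}\|F_{x|n}(\sA)\|^2 .
\end{equation}
Write $x|2n=w\,(x|n)$, so that $F_{x|2n}=F_{x|n}F_w$. Then (ii) follows from \eqref{e:wedge}, from \eqref{e:mult}, and from the bound (i) applied to $w$. Condition (iii) follows from degeneracy and \eqref{e:rankone}. Condition (iv) follows from Lemma~\ref{l:info} and Fatou's lemma.

Let $r_1\le r_0$ be given by Lemma~\ref{l:propagate}. The function $\lambda_1(t)$ is plurisubharmonic, so the set
\[
\{|t|\le r_1:\lambda_1(t)\ge\lambda_1(0)\}
\]
has positive measure. Take $t$ in this set. By \eqref{e:wedge}, $\lambda_1(t)>\lambda_2(t)$. Moreover $\|G_n^j(t)\|\ge e^{-o(n)}$ almost surely, so $\|R_n(t)\|/\prod_j\|G^j_n(t)\|\to0$. By \eqref{e:rankone}, the lines $e(\sA+t,x^j)$ fail to span. This proves (a).

In (b), conditions (i)--(iv) hold for the pair $(x,x')$, by domination and Lemma~\ref{l:info}(b). Applying (i) with $\sA+t$ as base point gives $\|G_n^j(t)\|\ge e^{-Cn|t|}$. So the same conclusion holds for all small $t$.
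\end{proof}

\section{Obtaining zero entropy}\label{s:zero}

\begin{proposition}\label{p:null}
Let $\mu$ be ergodic with entropy $h>0$, and let $1\le p<d$. Then $\mu$ is degenerate for $\wedge^p\sB$ only for a null set of $\sB\in\GL(d,\C)^k$.
\end{proposition}

\begin{proof}
Otherwise there is a compact set $\cT$ of such tuples, of positive measure, on which $\lambda_1-\lambda_2>2c$ and $r=\dim U(\sB,y)$ is constant. Here $c>0$ and $0<r<D$. We give $\cT$ its normalized Lebesgue measure. Fix $\varepsilon<h/(40\log k)$.

If $m$ is large and $\eta$ is small, then with probability greater than $1-\varepsilon/2$ (over $\sB$ and a sample $x^1,\dots,x^m$) some $r$ of the lines $e(\sB,x^j)$ have unit vectors whose exterior product has norm at least $\eta$. Those lines span $U(\sB,y)$. Fix such $m$ and $\eta$.

Let $\mathbf a=(x^1|N,\dots,x^m|N)$. Among the top left singular vectors of the matrices $F_{x^j|N}(\sB)$, choose $r$ with the largest exterior product, and call their span $\hat U(\sB,\mathbf a)$. By \eqref{e:rankone}, for large $N$,
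\[
\operatorname{dist}\big(\hat U(\sB,\mathbf a),U(\sB,y)\big)\le e^{-cN}\quad\text{with probability at least }1-\varepsilon .
\]

Now let $N=Ln$, where the integer $L$ will be chosen last and $n\to\infty$. Given the future $y$, draw $\mathbf a$ as above, and independently draw $\mathbf b$ in the same way from $\mu_{T^ny}$. Put $w=y|n$. Call the triple $(w,\mathbf a,\mathbf b)$ \emph{good} if
\[
\operatorname{dist}\big(F_w(\sB)\hat U(\sB,\mathbf a),\hat U(\sB,\mathbf b)\big)\le e^{Cn-cN}
\]
on at least nine tenths of $\cT$. Here $C$ depends only on $\cT$. Since $U$ is equivariant, Markov's inequality shows that the triple is good with probability at least $1-20\varepsilon$.

The words $\mathbf a,\mathbf b$ carry little information about $y$. Let $H_N=Nh+o(N)$ be the entropy of the $N$-marginal of $\mu$. Then $H(\mathbf a,\mathbf b)\le2mH_N$ and $H(\mathbf a,\mathbf b\mid y)=2mNh$. Hence
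\[
H(w\mid\mathbf a,\mathbf b)\ge nh-2m(H_N-Nh)=nh-o(n).
\]
If every pair $(\mathbf a,\mathbf b)$ had at most $4n+1$ good words, this entropy would be at most $20\varepsilon n\log k+O(\log n)$. That is impossible for large $n$, so some pair has more.

Centralizers of nontrivial elements of a free group are cyclic, and contain at most $4n+1$ elements of length at most $2n$. So there are good words $w_0,w_1,w_2$ for this pair such that $g=w_1w_0^{-1}$ and $g'=w_2w_0^{-1}$ do not commute. On seven tenths of $\cT$, both $F_g(\sB)$ and $F_{g'}(\sB)$ move $\hat U(\sB,\mathbf a)$ by at most $e^{Cn-cN}$. The polynomial of Lemma~\ref{l:irred} then satisfies $|P|\le e^{Cn-cLn}$ on that set.

The Remez inequality \cite{BrG} states that if $S$ is a subset of a convex body $K\subset\R^l$ and $Q$ is a real polynomial, then
\[
\sup_K|Q|\le(4l\,|K|/|S|)^{\deg Q}\sup_S|Q|.
\]
Apply it to $|P|^2$, with $K$ containing $\cT$ and the unit polydisc. We obtain $|P|\le e^{Cn-cLn}$ on the unit polydisc, with $C$ independent of $L$. But a nonzero integer polynomial has supremum at least $1$ there. Choosing $L>C/c$ gives a contradiction.
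\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zero}]
Let $\sA\in\cP^\star$ have algebraically independent entries and satisfy Proposition~\ref{p:persist}. By Propositions~\ref{p:degenerate}, \ref{p:persist} and~\ref{p:null}, every ergodic optimizing measure has zero entropy. By the variational principle, $K^\star(\sA)$ has zero topological entropy.

It remains to see that the set in the theorem is a $G_\delta$. The function $\lambda^\top$ is continuous \cite{Wi}, and $\lambda_1$ is upper semicontinuous in $(\sA,\mu)$. On $\cP^\bot$, $\lambda_1$ is jointly continuous. In both cases, limits of optimizing measures of a convergent sequence of tuples are optimizing. Entropy is upper semicontinuous on the shift, so $h_{\mathrm{top}}(K^\star(\sA))$ is upper semicontinuous in $\sA$.
\end{proof}

\section{Obtaining periodicity}\label{s:periodic}

Let $d=2$. We show that almost every $\sA\in\mathcal G\cap\cP^\star$ has a neighborhood on which the Mather set is finite. This proves Theorem~\ref{t:periodic}.

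We assume that $\sA$ has algebraically independent entries and satisfies Theorem~\ref{t:zero}, and that both $\sA$ and its transpose satisfy Proposition~\ref{p:persist}. Three further null sets will be discarded along the way.

\subsection{Limits of Mather sets}

Suppose first that $\star=\top$ and $|\det A_i|=e^{2\lambda^\top}$ for some $i$. Both eigenvalues of $A_i$ then have modulus $e^{\lambda^\top}$. By algebraic independence, $e^{-\lambda^\top}A_i$ is conjugate to an irrational rotation.

Multiply the other matrices by $e^s$. The values of $s$ for which $\lambda^\top$ equals $\frac12\log|\det A_i|$ form a half-line $(-\infty,s_0]$. By Fubini's theorem we may assume that $s_0>0$. An extremal norm for $s=s_0$ is invariant under the rotation, hence Euclidean, and in this norm $\tri{A_j}<\tri{A_i}$ for $j\ne i$. For $\sB$ near $\sA$, the matrix $B_i$ is conformal for a nearby norm, in which these inequalities persist. So $K^\top(\sB)$ is a fixed point.

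From now on we exclude this case. Let $\sB_j\to\sA$ be any sequence such that $K^\star(\sB_j)$ converges to a subshift $Z$ in the Hausdorff metric. \emph{It suffices to prove that $Z$ is finite}, because a finite subshift is of finite type, and so $K^\star(\sB_j)=Z$ for large $j$.

\begin{lemma}\label{l:Z}
The tuple $\sA$ is dominated over a subshift of finite type $Y\supset Z$, and some $v$ calibrates $Z$.
\end{lemma}

\begin{proof}
For $\star=\bot$, take a limit of the uniformly H\"older normalizations of \S\ref{ss:norm}.

For $\star=\top$, suitably scaled extremal norms of $\sB_j$ accumulate on a nonzero seminorm. Its kernel is $\sA$-invariant, hence trivial. So it is an extremal norm for $\sA$, and \eqref{e:extremal} holds for all words of $Z$. Since $|\det A_i|<e^{2\lambda^\top}$ for all $i$, the tuple is dominated over $Z$, hence over some $Y$. (Compare \cite{BGa}.)

Let $v(x)$ have norm one, so that $\psi\le\lambda^\top$. For $(x,y)\in Z$, choose unit vectors $u_n$ at which $A_{y_0}A_{x|n}$ attains its norm. The vectors $e^{-n\lambda^\top}A_{x|n}u_n$ have norm one, and $A_{y_0}$ expands them by $e^{\lambda^\top}$. They tend to $\pm v(x)$ by \eqref{e:rankone}. So $\psi(x,y)=\lambda^\top$.
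\end{proof}

All invariant measures on $Z$ are therefore optimizing, and $Z$ has zero entropy.

The \emph{Rauzy graph} $\Gamma_n(Z)$ has the words of $Z$ of length $n$ as vertices and those of length $n+1$ as edges. Every edge lies on a cycle, because $\Gamma_n(Z)=\Gamma_n(K^\star(\sB_j))$ for large $j$ and recurrent points are dense in Mather sets. We identify a cycle with the word $W$ that it spells, and write $W^\infty$ for the corresponding periodic point.

Put $\ell_W(\sB)=|W|^{-1}\log\rho(B_W)$, where $\rho$ is the spectral radius. If $W$ is a cycle of $\Gamma_n(Z)$ and $n$ is large, then $W^\infty\in Y$, and $\ell_W(\sA)$ is the average of the H\"older function $\psi$ along $W^\infty$. So
\begin{equation}\label{e:cycle}
|\ell_W(\sA)-\lambda^\star|\le Ce^{-cn}.
\end{equation}

\subsection{Jacobi matrices}

If all $\det A_i$ are positive, put $\sA'=\sA$. Otherwise $\sA$ has positive entries, and we choose a tuple $\sA'$ with positive determinants and positive, algebraically independent entries.

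In both cases the segment $[\sA,\sA']$ has a convex complex neighborhood $\cN$ on which $e(\sB,x)$ is holomorphic for all pasts $x$ in $Y$. (In the second case, all matrices on the segment contract the positive cone, even the singular ones.) Taking the logarithm of the multiplier along $e$, we get a bounded function $\varphi(\sB,\omega)$ on $\cN\times Y$. It is holomorphic in $\sB$, real for real $\sB$, and uniformly H\"older in $\omega$. The function $\ell_\mu=\int\varphi\,d\mu$ has real part $\lambda_1(\cdot,\mu)$. For periodic measures, it extends $\ell_W$ holomorphically.

Define
\[
\begin{pmatrix}a_i&b_i\\c_i&d_i\end{pmatrix}=\frac{A_i'}{\sqrt{\det A_i'}},\qquad
S_i(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix}\begin{pmatrix}a_i&b_i\\c_i&d_i\end{pmatrix}.
\]
The $c_i$ are nonzero, the $|c_i|$ are distinct, and so are the $a_i/c_i$. The matrix $S_i(z)$ acts on the Riemann sphere by
\[
\zeta\mapsto z+\frac{a_i}{c_i}-\frac{c_i^{-2}}{\zeta+d_i/c_i}.
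\]
Thus, up to signs and a bounded conjugacy, $S(z)$ is the transfer cocycle at energy $z$ of a Jacobi matrix. The off-diagonal entries of that matrix are $1/|c_{\omega_n}|$, and its diagonal entries are $-a_{\omega_{n-1}}/c_{\omega_{n-1}}-d_{\omega_n}/c_{\omega_n}$.

For nonreal $z$, the cocycle $S(z)$ is dominated over the full shift. For $z$ in the upper half-plane $\HH$, its direction $e(z,x)$ lies in $\HH$. As $z\to i\infty$ we have $e(z,x)=z+a_j/c_j+O(1/z)$, where $j$ is the last letter of $x$. Recovering the letters one at a time, we see that
\begin{equation}\label{e:weyl}
\text{the function $e(\cdot,x)$ on $\HH$ determines $x$.}
\end{equation}

For ergodic $\mu$, let $L_\mu(z)$ be the Lyapunov exponent of $S(z)$. We use three classical facts \cite[Chapters~5 and~7]{Te}.
\begin{enumerate}
\item[(J1)] Thouless formula: $L_\mu(z)=\int\log|z-E|\,d\nu_\mu(E)+\mathrm{const}$. The density of states $\nu_\mu$ is a nonatomic probability measure on an interval $[-R,R]$ that does not depend on $\mu$. It vanishes on any open interval of energies at which $S$ is dominated over the support of $\mu$.
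\item[(J2)] If $\nu_W$ is the density of states of $W^\infty$, and $S_W(E)$ is hyperbolic, then $|W|\,\nu_W(-\infty,E)\in\Z$.
\item[(J3)] Kotani's theorem \cite{Ko}, in its Jacobi form (see also \cite{BP}): if the coefficients take finitely many values and are not periodic, then $L_\mu(E)>0$ for almost every $E\in\R$.
\end{enumerate}

\subsection{The order structure}

\begin{lemma}\label{l:inj}
On $Z$, the line $e(x)$ determines $x$, and the line $\ker\xi(y)$ determines $y$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:persist}(b), an equality $e(x)=e(x')$ holds near $\sA$. It then holds on $\cN$, hence for $S(z)$ with $z$ near $0$, hence for all $z\in\HH$. Now apply \eqref{e:weyl}. For futures, transpose the matrices and reverse time.
\end{proof}

Let $\alpha(\omega)$ and $\sigma(\omega)$ be the angles of $e(x)$ and $\ker\xi(y)$. If $\omega,\omega'\in Z$ are close, then $(x',y)$ and $(x,y')$ belong to $Y$. Multiplying two instances of \eqref{e:cross} compares with $1$ the number
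\[
\frac{\sin(\alpha'-\sigma)\sin(\alpha-\sigma')}{\sin(\alpha-\sigma)\sin(\alpha'-\sigma')}
=1-\frac{\sin(\alpha-\alpha')\sin(\sigma-\sigma')}{\sin(\alpha-\sigma)\sin(\alpha'-\sigma')} .
\]
This is the cross-ratio inequality of \cite{BM,BR}. With the sign $+$ for $\top$ and $-$ for $\bot$, it says that
\begin{equation}\label{e:mono}
\pm(\alpha-\alpha')(\sigma-\sigma')\ge0\quad\text{for all sufficiently close }\omega,\omega'\in Z .
\end{equation}

\begin{lemma}\label{l:iet}
Let $X\subset Z$ be an infinite minimal set. There are integers $m,q_0$ such that, for every $n\ge1$, $X$ has at most $mn$ words of length $n$, and the greatest common divisor of the cycle lengths of $\Gamma_n(X)$ is at most $q_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:inj} and \eqref{e:mono}, the function $\alpha\pm\sigma$ is locally injective on $X$. Using it on the pieces of a fine clopen partition, we identify $X$ with a Cantor subset of $\R$. Each $A_i$ acts on both angles by the same circle homeomorphism, so $T$ is locally monotone.

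Clopen subsets of $X$ are finite unions of intervals of $X$. Hence we can split $X$ into clopen intervals $I_1,\dots,I_m$ such that, on each $I_j$, the letter $\omega_0$ is constant, $T$ is monotone, and $TI_j$ is an interval. By induction, the itineraries of length $n$ define a partition into at most $mn$ intervals. This proves the first claim.

A \emph{gap} is a pair of consecutive points of $X$. The map $T$ sends each gap inside some $I_j$ to a gap, and $T^{-1}$ does the same for gaps inside some $TI_j$. Call a gap \emph{exceptional} if its forward orbit reaches a gap between two of the $I_j$, and its backward orbit reaches a gap between two of the $TI_j$. There are finitely many exceptional gaps, say $q_0-1$.

Let $q$ be the greatest common divisor in the statement. Since $\Gamma_n(X)$ is strongly connected, there is a continuous $f\colon X\to\Z/q\Z$ with $f\circ T=f+1$. It jumps across finitely many gaps, and across at least $q-1$. The images and preimages of these gaps, as long as they are defined, are again jumps of $f$. Since $X$ has no periodic points, all jumps are exceptional. So $q\le q_0$.
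\end{proof}

\subsection{Minimal sets are periodic}

\begin{lemma}\label{l:cycles}
After discarding a null set of tuples $\sA$, the following holds. For $X$ as above, there is a complex neighborhood of $\sA'$ on which
\[
|\ell_W-\ell_{W'}|\le C\exp(-cn^{1/4})
\]
for all large $n$ and all simple cycles $W,W'$ of $\Gamma_n(X)$.
\end{lemma}

\begin{proof}
Put $l=\lfloor n^{1/3}\rfloor$. Let $\mathcal W_{m,n}$ be the set of words $W$ of length at most $mn$ such that $W^\infty$ has at most $ml$ factors of length $l$. Such a word is specified by listing these factors and then cutting $W$ into blocks of length $l$. Hence $\log\#\mathcal W_{m,n}=O_m(n^{2/3}\log n)$.

Let $\sA_0$ be a rational tuple. For each pair $W,W'\in\mathcal W_{m,n}$ whose products at $\sA_0$ have eigenvalues of distinct moduli, let $P$ be the Taylor polynomial of degree $n$ of $\ell_W-\ell_{W'}$ at $\sA_0$. Apply Lemma~\ref{l:double} to the uniform measure on these polynomials. For almost every $\sA$, all $m$ and $\sA_0$, and all large $n$, every such $P$ satisfies $\Lambda(P,\sA)\le\exp(n^{3/4})$.

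By Lemma~\ref{l:iet}, the simple cycles of $\Gamma_n(X)$ belong to $\mathcal W_{m,n}$. Choose $\sA_0$ so close to $\sA$ that the Taylor remainders are $O(2^{-n})$ near $\sA$. By \eqref{e:cycle} and \eqref{e:double}, $|\ell_W-\ell_{W'}|\le Ce^{-cn}$ on the polydisc of radius $\exp(-n^{3/4})$ about $\sA$.

These functions are uniformly bounded on $\cN$. The three circles theorem gives the stated bound on a fixed polydisc about $\sA$. Finitely many further applications carry it to $\sA'$.
\end{proof}

\begin{proposition}\label{p:minimal}
Every minimal subset of $Z$ is a periodic orbit.
\end{proposition}

\begin{proof}
Suppose that $X\subset Z$ is minimal and infinite. Below, $W$ and $W'$ are simple cycles of $\Gamma_n(X)$.

\emph{Step 1: all invariant measures on $X$ have the same exponent.}
The $(n+1)$-marginal of an invariant measure $\mu$ on $X$ is a convex combination of those of simple cycles. By Lemma~\ref{l:cycles}, $\ell_W\to\ell_\mu$ near $\sA'$ as $n\to\infty$. In particular $\ell_\mu$ does not depend on $\mu$.

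Rescaling one matrix at a time shows that the letter frequencies do not depend on $\mu$. Hence neither does $L_\mu(z)$ for $z$ near $0$. By harmonicity off the real axis and (J1), $L_\mu=L$ and $\nu_\mu=\nu$ are independent of $\mu$.

\emph{Step 2: $S(E)$ is dominated over $X$ for almost every $E\in\R$.}
This step is close in spirit to the uniformity results in \cite{BP,GLNS}. For words $w$ of $X$, put $g_w(z)=|w|^{-1}\log\|S_w(z)\|$. By Step 1 and the semi-uniform subadditive ergodic theorem \cite[Theorem~A.3]{Mo13},
\begin{equation}\label{e:upper}
\limsup_{|w|\to\infty}g_w(z)\le L(z)\quad\text{for every }z.
\end{equation}
At $z=i$, domination makes $|w|g_w$ a Birkhoff sum of a continuous function, up to a bounded error. So $g_w(i)\to L(i)$.

Let $\varpi$ be the harmonic measure of $\HH$ at $i$. The functions $g_w$ are subharmonic, with $0\le g_w\le C+\log(1+|z|)$. Hence $g_w(i)\le\int g_w\,d\varpi$, while $L(i)=\int L\,d\varpi$ by (J1). Together with \eqref{e:upper}, this gives $g_w\to L$ in $L^1(\varpi)$ as $|w|\to\infty$.

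By Lemma~\ref{l:iet}, there are infinitely many $n$ for which $\Gamma_n(X)$ has at most $m$ more edges than vertices. For such $n$, at most $2m$ edges leave vertices of out-degree at least two. Follow each of these edges until the next such vertex. This produces at most $2m$ words of $X$, with lengths between $n$ and $(m+2)n$, which together contain every word of $X$ of length $n$.

Along a subsequence of these $n$, and for almost every $E$, all these long words satisfy $g_w(E)\to L(E)$. Apply \eqref{e:upper} to their prefixes and suffixes. It follows that
\[
\log\|S_w(E)\|=L(E)|w|+o(n)\quad\text{for all words $w$ of $X$ with }|w|\le n.
\]
By (J3) we may assume that $L(E)>0$.

Let $l=\lfloor n/2\rfloor$, and let $ww'$ be a word of $X$ with $|w|=|w'|=l$. Then $\|S_{ww'}\|\ge e^{-o(l)}\|S_w\|\,\|S_{w'}\|$. So the top left singular direction of $S_w$ makes an angle at least $e^{-o(l)}$ with the most contracted direction of $S_{w'}$. For large $n$, it follows that $S_{w'}$ maps the cone of aperture $e^{-L(E)l/2}$ about the top left singular direction of $S_w$ into the corresponding cone for $w'$. It also expands the vectors of that cone by $e^{L(E)l-o(l)}$. Norms therefore grow uniformly exponentially on $X$. Since the determinants equal $1$, this is domination.

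\emph{Step 3: gap labels.}
Let $E\in[-R,R]$ be an energy at which $S(E)$ is dominated over $X$. For large $n$, all the measures $\nu_W$ vanish on a fixed neighborhood of $E$. Hence the functions
\[
\Phi_W(z)=\int\frac{d\nu_W(E')}{z-E'}
\]
are holomorphic and locally uniformly bounded on a fixed connected open set. This set contains $\C\setminus\R$, the point $E$, and the point $-2R$.

Near $z=0$, the function $\Phi_W$ is the $z$-derivative of $\ell_W$ evaluated at the tuple $\big(\sqrt{\det A_i'}\,S_i(z)\big)_i$. By Lemma~\ref{l:cycles} and the two-constants theorem, $\Phi_W-\Phi_{W'}=O(\exp(-cn^{1/4}))$ on the circle with diameter $[-2R,E]$. Integrating over this circle,
\[
\nu_W(-\infty,E)-\nu_{W'}(-\infty,E)=O(\exp(-cn^{1/4})).
\]

By (J2), both terms are rational with denominators at most $mn$. So they are equal for large $n$. Their common value becomes an integer when multiplied by the length of any simple cycle. By Lemma~\ref{l:iet}, it lies in $\frac1{q_0!}\Z$. By Step 1 and Vitali's theorem, it tends to $\nu(-\infty,E)$ as $n\to\infty$.

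Thus the continuous function $E\mapsto\nu(-\infty,E)$, which goes from $0$ to $1$ on $[-R,R]$, takes finitely many values on a dense subset. This is a contradiction.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t:periodic}}

\begin{lemma}\label{l:near}
A point of $Z$ that is close enough to a periodic point $\pi\in Z$ has the same past or the same future as $\pi$.
\end{lemma}

\begin{proof}
Let $q$ be an even period of $\pi$. Take an affine coordinate $\zeta$ on the projective line in which the two directions of $\pi$ are $e=0$ and $\ker\xi=\infty$. For $\omega$ near $\pi$, let $a=\zeta(e(x))$ and $s=-1/\zeta(\ker\xi(y))$. Then $T^q$ acts by $(a,s)\mapsto(\theta a,s/\theta)$ with $0<\theta<1$.

Apply \eqref{e:mono} to the pairs $(\pi,\omega)$ and $(\omega,T^q\omega)$. We get $\pm as\ge0$ and $\pm(1-\theta)(1-\theta^{-1})as\ge0$. So $as=0$, and Lemma~\ref{l:inj} applies.
\end{proof}

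It follows that $Z$ has finitely many periodic orbits. Otherwise they would accumulate on a subshift, which contains a periodic point by Proposition~\ref{p:minimal}, and this contradicts Lemma~\ref{l:near}.

By Proposition~\ref{p:minimal} and compactness, every orbit in $Z$ visits the neighborhoods given by Lemma~\ref{l:near} with bounded gaps. So every nonperiodic point of $Z$ consists of two periodic tails joined by a word of bounded length. In particular $Z$ has finitely many orbits.

Suppose that one of them is not periodic. For large $n$, a cycle of $\Gamma_n(Z)$ through its central word consists of long periodic stretches, joined as in the nonperiodic orbits of $Z$. We obtain a closed chain of nonperiodic points
\[
{}^\infty W_j\,Q_j\,W_{j+1}^\infty\in Z\qquad(j\in\Z/r\Z).
\]
We may take all $W_j$ of the same length $q$. Put $b=\sum_j|Q_j|$. Let $\rho_j$ be the leading eigenvalue of $B_{W_j}$, let $\Pi_j$ be its spectral projection, and let
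\[
\Theta=\tr(B_{Q_r}\Pi_r\cdots B_{Q_1}\Pi_1).
\]

At $\sB=\sA$ we have $|\rho_j|=e^{q\lambda^\star}$. Applying \eqref{e:cycle} to the cycles $W_1^nQ_1\cdots W_r^nQ_r$ and letting $n\to\infty$, we get $|\Theta|=e^{b\lambda^\star}$. Therefore
\begin{equation}\label{e:chain}
\rho_j^2=\rho_1^2\quad\text{for all }j,\qquad\Theta^{2q}=\rho_1^{2b}.
\end{equation}

There are countably many relations of this form, and each is real analytic on its domain. After discarding a null set, they hold at $\sA$ only if they hold near $\sA$. So \eqref{e:chain} holds on $\cN$. Both sides of each relation are homogeneous in each matrix, necessarily with the same degrees. Hence \eqref{e:chain} holds for $S(z)$ with $z$ near $0$, and therefore for all $z\in\HH$.

The trace of $S_{W_1}(z)$ is a nonconstant polynomial whose roots are all real. So $S_{W_1}(E)$ is elliptic for $E$ in some interval, and by \eqref{e:chain} so are all the $S_{W_j}(E)$. The leading eigenvalues and eigendirections continue holomorphically from $\HH$ across this interval.

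For such $E$ we have $|\rho_j|=1$, and the eigenvectors are $v_j$ and $\bar v_j$, with the direction of $v_j$ in $\HH$. Normalize them so that $\det(v_j,\bar v_j)=i$, and write
\[
S_{Q_j}(E)\,v_j=\alpha_jv_{j+1}+\beta_j\bar v_{j+1}.
\]
The matrix $S_{Q_j}(E)$ is real with determinant $1$, so $|\alpha_j|^2-|\beta_j|^2=1$. On the other hand, $\prod_j|\alpha_j|=|\Theta|=1$ by \eqref{e:chain}. Hence every $\beta_j$ vanishes on the interval.

By analytic continuation, $e(z,{}^\infty W_1Q_1)=e(z,{}^\infty W_2)$ for all $z\in\HH$. By \eqref{e:weyl} these two pasts coincide, so the point ${}^\infty W_1Q_1W_2^\infty$ is periodic. This contradiction shows that $Z$ is finite, and proves Theorem~\ref{t:periodic}.\qed

\appendix
\section{Complement}\label{s:appendix}

\subsection{The exceptional sets}

Neither theorem holds for all tuples. If $A_1=\dots=A_k$, every measure is optimizing. Infinite Mather sets of zero entropy occur within $\mathcal G$ \cite{JP}.

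Our exceptional sets are not explicit. In particular, Theorem~\ref{t:zero} does not imply the theorem of \cite{BR} for an individual nonoverlapping tuple. It would be interesting to know whether the tuples with positive entropy lie in countably many proper algebraic subvarieties.

\subsection{Open cases of the generic finiteness conjecture}

We have not proved Theorem~\ref{t:periodic} for $2\times2$ tuples outside $\mathcal G$. For these, some off-diagonal entries of the Jacobi matrices are imaginary. We then cannot continue an identity from $z=0$ to $z=\infty$, as required for Lemma~\ref{l:inj}, and Kotani's theorem is not available. For $d\ge3$ the order structure \eqref{e:mono} is lost as well. In these cases we obtain only the zero entropy given by Theorem~\ref{t:zero}.

\end{document}
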